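\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),font=\upshape,noitemsep}

\newcommand{\M}[1]{\mathbb{M}_{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\MU}{\mathscr{MU}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\St}{\mathscr{S}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathsf{id}}
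\newcommand{\tr}{\mathsf{tr}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Eventual mixed unitarity of tensor powers of unital quantum channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The asymptotic quantum Birkhoff conjecture predicted that the tensor powers of every unital quantum channel approach the mixed unitary channels. Haagerup and Musat disproved it, which left the problem of describing the channels for which it holds. We solve this problem for all channels off the boundary of one convex body. Let $\F(d)$ be the closure of the set of channels on $\M d$ that can be implemented with a maximally mixed ancilla. The conjecture is known to fail outside $\F(d)$. We prove that throughout the interior of $\F(d)$, all sufficiently large tensor powers are \emph{exactly} mixed unitary.

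We also treat two classes of boundary points. For the qutrit Holevo--Werner family $T_\lambda$ we show that the conjecture holds if and only if $\lambda\geq 2/27$; it was known for $\lambda\geq1/4$. Finally, we show that no algorithm decides whether a given channel satisfies the conjecture, or whether it has a mixed unitary tensor power. The main tool is a ball around a conditional expectation whose elements remain mixed unitary after tensoring with channels of arbitrarily large dimension.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{unital quantum channel} on the algebra $\M d$ of complex $d\times d$ matrices is a completely positive (CP) map that preserves the identity and the trace. It is \emph{mixed unitary} if it is a convex combination of maps $X\mapsto U^*XU$ with $U$ unitary. These are exactly the channels whose noise can be undone after a measurement of the environment \cite{GW03}. The analogue of Birkhoff's theorem, that every unital channel is mixed unitary, is true for $d=2$ and false for $d\geq3$ \cite{Tre86,KM87,LS93}.

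Smolin, Verstraete and Winter \cite{SVW05} suggested that Birkhoff's theorem is restored by taking many copies. Write $\beta(\Phi)$ for the distance, in the completely bounded norm, from $\Phi$ to the mixed unitary channels. One says that $\Phi$ has the \emph{asymptotic quantum Birkhoff property} (AQBP) if
\[
\lim_{k\to\infty}\beta(\Phi^{\otimes k})=0 .
\]
Whether every unital channel has this property is Problem 30 of \cite{OQP}. Haagerup and Musat \cite{HM11} showed that the answer is no. Their argument gives the necessary condition $\Phi\in\F(d)$, where $\F(d)$ is the closure of the set of channels obtained by coupling the system unitarily to a maximally mixed ancilla. Equivalently, $\Phi$ must be factorizable through an algebra that embeds in an ultrapower of the hyperfinite II$_1$ factor \cite[Theorem 3.6]{HM15}. This condition is not sufficient, since a Schur channel has the AQBP only if it is already mixed unitary \cite{HM15,YDX12}.

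It has remained open which channels do have the AQBP. Apart from mixed unitary channels, the positive results known to us concern special symmetric families. The standard test case is the family $T_\lambda=\lambda W_3^++(1-\lambda)W_3^-$ of mixtures of the two Holevo--Werner channels on $\M3$. Mendl and Wolf \cite{MW09} proved that $T_\lambda$ is mixed unitary exactly when $\lambda\geq1/3$, and that $T_\lambda^{\otimes2}$ is mixed unitary for some smaller $\lambda$. They also observed that tensoring with a completely depolarizing channel can make a channel mixed unitary. Haagerup and Musat \cite{HM15} established the AQBP for $\lambda\geq1/4$ and showed that it fails for $\lambda<2/27$. The range in between was left undecided.

Our approach comes from the work of Bhat and Devendra \cite{BD25} on ordinary powers. They prove that $\Phi^n$ is mixed unitary for all large $n$, for every unital channel $\Phi$. After a unitary correction, the powers converge to a conditional expectation. By theorems of Watrous \cite{Wat09} and of Kribs, Levick, Pereira and Rahaman \cite{KLPR24}, that expectation is surrounded by a ball of mixed unitary channels, relative to the channels fixing its range. Convergence therefore turns into exact membership after finitely many steps.

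For tensor powers the dimension grows, and these balls shrink with it. We get around this by using a ball on a fixed number of tensor factors only. Theorem \ref{thm-ball} shows that this ball can be tensored with a channel of any dimension, provided that the channel needs only a small ancilla. The factors carrying the conditional expectation act as the ancilla for all the others, and the ball absorbs the rare terms in which too few factors carry it.

Our main result, Theorem \ref{thm-main}, says that \emph{if $\Phi$ lies in the interior of $\F(d)$, then $\Phi^{\otimes k}$ is mixed unitary for all large $k$}. Thus the closure of the set of channels with the AQBP is exactly $\F(d)$. Off the boundary of $\F(d)$, which is nowhere dense and of measure zero, the AQBP is equivalent to membership in $\F(d)$ and also to exact mixed unitarity of all large tensor powers. One consequence is that a fixed amount of depolarizing noise, independent of the dimension, gives every unital channel this exact property (Corollary \ref{cor-noise}). Another is that the AQBP is undecidable (Theorem \ref{thm-undecidable}).

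On the boundary both behaviors occur. We give a dichotomy for the faces of $\F(d)$ determined by subalgebras (Theorem \ref{thm-faces}), and a sufficient condition that covers every channel with a finite-dimensional ancilla and an invertible Choi matrix (Theorem \ref{thm-boundary}). This decides the AQBP for the whole family $T_\lambda$ (Theorem \ref{thm-HW}). We do not classify all boundary points; see Remark \ref{rmk-open}.

The paper is arranged as follows. Section 2 fixes notation and recalls the known obstructions. Section 3 constructs the ball, and Section 4 applies it to tensor powers. Section 5 deals with the boundary and with the Holevo--Werner channels. Section 6 proves undecidability.

\section{Background}

\subsection{Notations}
Throughout, $d\geq2$. We write $\tau_d$, or simply $\tau$, for the normalized trace, $E_{ij}$ for the matrix units, and $\norm X_2=\tau(X^*X)^{1/2}$. We put $\Ad_V(X)=V^*XV$, and $\delta_d(X)=\tau_d(X)I_d$ is the completely depolarizing channel. For a linear map $\Phi$ on $\M d$, $\norm\Phi$ is its operator norm on the Hilbert space $(\M d,\norm\cdot_2)$, and $\norm\Phi_\cb$ is its completely bounded norm. Unital channels are contractions in both norms. A CP map satisfies $\norm\Phi_\cb=\norm{\Phi(I)}$.

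The set $\MU(d)$ of mixed unitary channels is compact and convex. Mixed unitarity is preserved by compositions, tensor products and permutations of tensor factors. We permute tensor factors without comment.

Up to a unitary change of basis, a unital $C^*$-subalgebra $\B\subseteq\M N$ and its commutant are
\begin{equation}\label{eq-structure}
\B=\bigoplus_i\M{n_i}\otimes I_{\mu_i},\qquad \B'=\bigoplus_iI_{n_i}\otimes\M{\mu_i}.
\end{equation}
We call the $\mu_i$ the \emph{multiplicities} of $\B$. They are all at least $2$ if and only if $\B$ contains no rank one projection. The trace-preserving conditional expectation $\E_\B$ is the orthogonal projection onto $\B$. It is the average of $\Ad_g$ over the unitary group of $\B'$, so it is mixed unitary. We have $\E_\A\otimes\E_\B=\E_{\A\otimes\B}$, and multiplicities multiply under tensor products.

Let $\W(\B)$ be the real affine space of Hermitian preserving, unital, trace-preserving $\B$-bimodule maps on $\M N$. A unital channel that \emph{fixes} $\B$, meaning that it fixes every element of $\B$, lies in $\W(\B)$, because $\B$ is in its multiplicative domain. We write $\W(d)=\W(\C I_d)$. Interiors and boundaries are taken in $\W(d)$.

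\begin{defn}
A unital channel $\Phi$ has \emph{eventually mixed unitary tensor powers} if there is $k_0$ such that $\Phi^{\otimes k}$ is mixed unitary for all $k\geq k_0$.
\end{defn}

\subsection{Channels with a maximally mixed ancilla}

\begin{defn}
For a unitary $u\in\M d\otimes\M m$, let
\[
\Phi_u(X)=(\id\otimes\tau_m)\big(u^*(X\otimes I_m)u\big),\qquad X\in\M d .
\]
Let $\N_m(d)$ be the convex hull of these channels. Put
\[
\St_m(d)=\bigcap_{\mu\geq m}\N_\mu(d),\qquad \F(d)=\overline{\bigcup_{m\geq1}\N_m(d)} .
\]
\end{defn}

Each $\N_m(d)$ is compact and contains $\MU(d)$. Parts (i) and (iii) of the next lemma are essentially in \cite[Section 3]{HM15}. Part (ii) says that one ancilla can be reused any number of times.

\begin{lem}\label{lem-basic}
The following hold.
\begin{enumerate}
\item $\Phi\in\N_m(d)$ if and only if $\Phi\otimes\delta_m\in\MU(dm)$.
\item If $\Phi_1\in\N_m(d_1)$ and $\Phi_2\in\N_m(d_2)$, then $\Phi_1\otimes\Phi_2\in\N_m(d_1d_2)$. The same is true with $\St_m$ in place of $\N_m$.
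\item If $\Phi\in\N_m(d)$ and $\mu\geq1$, then $(1-t)\Phi+t\,\id\in\N_\mu(d)$ for some $t\in[0,1]$ with $t\leq m/\mu$.
\item $\F(d)$ is compact and convex, and the channels $\Phi_u$ are dense in it.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\Phi_u\otimes\delta_m=(\id\otimes\delta_m)\circ\Ad_u\circ(\id\otimes\delta_m)$, which is mixed unitary. Conversely, if $\Phi\otimes\delta_m=\sum_jc_j\Ad_{u_j}$, then $\Phi=\sum_jc_j\Phi_{u_j}$.

(ii) Use (i) and the identity $\Phi_1\otimes\Phi_2\otimes\delta_m=(\Phi_1\otimes\id\otimes\delta_m)\circ(\id\otimes\Phi_2\otimes\delta_m)$.

(iii) Write $\mu=qm+r$ with $0\leq r<m$. The direct sum of $q$ copies of $u$ and of $I_d\otimes I_r$ implements $(1-r/\mu)\Phi_u+(r/\mu)\id$. Now take convex combinations.

(iv) Direct sums show that a rational convex combination of channels $\Phi_u$ is again of this form.
\end{proof}

We recall the two obstructions of Haagerup and Musat. The first is the argument of \cite[Theorem 6.1]{HM11}. The second is stated for Schur channels in \cite[Theorem 2.4]{HM15}, and their proof gives the following form.

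\begin{prop}\label{prop-obstruction}
Let $\Phi$ be a unital channel on $\M d$ and let $k\geq1$.
\begin{enumerate}
\item The cb-distance from $\Phi$ to $\N_{d^{k-1}}(d)$ is at most $\beta(\Phi^{\otimes k})$. Hence $\Phi\in\F(d)$ if $\Phi$ has the AQBP or has a mixed unitary tensor power.
\item If $\Phi$ maps some rank one projection to a rank one projection, then $\beta(\Phi)\leq2\beta(\Phi^{\otimes k})$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a mixed unitary channel $\Gamma=\sum_jc_j\Ad_{U_j}$ at distance $\alpha=\beta(\Phi^{\otimes k})$ from $\Phi^{\otimes k}$.

(i) The map $X\mapsto(\id\otimes\tau)\Gamma(X\otimes I)$ equals $\sum_jc_j\Phi_{U_j}$ and is within $\alpha$ of $\Phi$.

(ii) There are unit vectors $\xi,\eta$ with $\Phi^{\otimes(k-1)}(\xi\xi^*)=\eta\eta^*$. Put $b_j=(I\otimes\xi^*)U_j(I\otimes\eta)$ and $R=\sum_jc_j\Ad_{b_j}$. Then $R(X)=(I\otimes\eta^*)\Gamma(X\otimes\xi\xi^*)(I\otimes\eta)$, so $\norm{\Phi-R}_\cb\leq\alpha$. Write each contraction $b_j$ as $(v_j+w_j)/2$ with $v_j,w_j$ unitary, and let $\Gamma'=\frac12\sum_jc_j(\Ad_{v_j}+\Ad_{w_j})$. The map $\Gamma'-R=\frac14\sum_jc_j\Ad_{v_j-w_j}$ is CP. Its cb-norm is therefore $\norm{I-R(I)}\leq\alpha$.
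\end{proof}

\section{Mixed unitary balls around conditional expectations}

We first show that a conditional expectation with large multiplicities can serve as an ancilla.

\begin{lem}\label{lem-supply}
Let $\B\subseteq\M N$ have multiplicities $\mu_i$, and let $\Theta$ be a unital channel on $\M D$.
\begin{enumerate}
\item If $\Theta\in\St_m(D)$ and $\mu_i\geq m$ for all $i$, then $\E_\B\otimes\Theta$ is mixed unitary.
\item If $\Theta\in\N_m(D)$ and $\mu_i\geq\mu$ for all $i$, then $\beta(\E_\B\otimes\Theta)\leq2m/\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_i$ be the minimal central projections in \eqref{eq-structure}, and put $\E_i=\E_\B\circ\Ad_{P_i}$, so that $\E_\B=\sum_i\E_i$. Given unitaries $u_i\in\M{\mu_i}\otimes\M D$, let $U=\bigoplus_iI_{n_i}\otimes u_i$. Regarding $\M{\mu_i}$ as the ancilla of $u_i$, we have
\[
(\E_\B\otimes\id)\circ\Ad_U\circ(\E_\B\otimes\id)=\sum_i\E_i\otimes\Phi_{u_i}.
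\]
The left side is mixed unitary. By convexity, $\sum_i\E_i\otimes\Theta_i$ is mixed unitary whenever $\Theta_i\in\N_{\mu_i}(D)$ for every $i$. This gives (i).

For (ii), take $\Theta_i=(1-t_i)\Theta+t_i\,\id$ with $t_i\leq m/\mu$, as in Lemma \ref{lem-basic}(iii). The difference from $\E_\B\otimes\Theta$ is $(\sum_it_i\E_i)\otimes(\id-\Theta)$. Its first factor is CP and has cb-norm $\norm{\sum_it_iP_i}\leq m/\mu$.
\end{proof}

Next we describe $\W(\B)$. With $\B$ as in \eqref{eq-structure}, we have $\M N=\bigoplus_{i,j}\M{n_i\times n_j}\otimes\M{\mu_i\times\mu_j}$. Let $H_{ij}=\M{\mu_i\times\mu_j}$ for $i\neq j$, and let $H_{ii}$ be the space of traceless matrices in $\M{\mu_i}$. Then
\[
\B^\perp=\bigoplus_{i,j}\M{n_i\times n_j}\otimes H_{ij}.
\]
Below, $\alpha$ runs over the pairs $(i,j)$ with $H_{ij}\neq0$.

A map $\Lambda\in\W(\B)$ fixes $\B$. It also leaves $\B^\perp$ invariant, since $\tau(b^*\Lambda(X))=\tau(b^*X)$ for $b\in\B$. The spaces $\M{n_i\times n_j}$ are pairwise inequivalent irreducible $\B$-bimodules. By Schur's lemma,
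\begin{equation}\label{eq-blocks}
\Lambda=\E_\B+\bigoplus_\alpha\id\otimes Y_\alpha,\qquad \norm{\Lambda-\E_\B}=\max_\alpha\norm{Y_\alpha},
\end{equation}
where $Y_\alpha$ is an operator on $H_\alpha$ and the direct sum is extended by zero on $\B$.

If $\CC\supseteq\B$ is another $C^*$-subalgebra of $\M N$, then $\E_\CC\in\W(\B)$. Its blocks in \eqref{eq-blocks} are orthogonal projections $Q_\alpha$. We call $\CC$ \emph{full over} $\B$ if $Q_\alpha\neq0$ for every $\alpha$. The next proof adapts the method of averaging over the unitary group used by Watrous \cite{Wat09}.

\begin{lem}\label{lem-orbit}
Let $\CC$ be full over $\B\subseteq\M N$. Every $\Lambda\in\W(\B)$ with $\norm{\Lambda-\E_\B}\leq N^{-4}$ is a convex combination of the maps
\[
\Gamma_{g,h}=\Ad_{g^*}\circ\E_\CC\circ\Ad_h,\qquad g,h\text{ unitaries in }\B'.
\]
\end{lem}

\begin{proof}
The unitary group of $\B'$ is $G=\prod_i\mathbb U(\mu_i)$. It acts on $H_{ij}$ by $\pi_{ij}(g)Z=g_iZg_j^*$. The representations $\pi_\alpha$ are irreducible and nontrivial. They are also pairwise inequivalent. Indeed, for $i\neq j$ the center of $G$ acts by the character $z_i\bar z_j$, which determines $(i,j)$, while $\pi_{ii}$ is trivial on the center and is nontrivial only on the $i$th factor of $G$.

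The blocks of $\Gamma_{g,h}$ are $Q_\alpha(g,h)=\pi_\alpha(g)Q_\alpha\pi_\alpha(h)^*$. The corresponding representations of $G\times G$ on the spaces $\mathrm{End}(H_\alpha)$ are again irreducible, nontrivial and pairwise inequivalent. Let $d_\alpha=\dim H_\alpha$ and $q_\alpha=\operatorname{rank}Q_\alpha\geq1$, and let $Y_\alpha$ be the blocks of $\Lambda$. For Haar probability measure, the Schur orthogonality relations give $\iint Q_\alpha(g,h)\,dg\,dh=0$ and
\[
\iint\tr\big(Q_\alpha(g,h)^*Y_\alpha\big)\,Q_{\alpha'}(g,h)\,dg\,dh=
\begin{cases}q_\alpha d_\alpha^{-2}\,Y_\alpha&\text{if }\alpha'=\alpha,\\0&\text{otherwise.}\end{cases}
\]
Hence the function
\[
f(g,h)=1+\sum_\alpha\frac{d_\alpha^2}{q_\alpha}\,\tr\big(Q_\alpha(g,h)^*Y_\alpha\big)
\]
satisfies $\iint f=1$ and $\iint f(g,h)\,\Gamma_{g,h}\,dg\,dh=\Lambda$. Since $\Lambda$ and all the $\Gamma_{g,h}$ are Hermitian preserving, both identities remain true for $\operatorname{Re}f$.

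Finally, $|\tr(Q_\alpha(g,h)^*Y_\alpha)|\leq q_\alpha\norm{Y_\alpha}$ and $\sum_\alpha d_\alpha\leq N^2$. Therefore
\[
|f-1|\leq\norm{\Lambda-\E_\B}\sum_\alpha d_\alpha^2\leq1 .
\]
So $\operatorname{Re}f$ is a probability density. Thus $\Lambda$ lies in the closed convex hull of the compact set $\{\Gamma_{g,h}\}$, which in finite dimension is its convex hull.
\end{proof}

The algebra $\CC=\M N$ is full over every $\B$. This choice recovers the ball of \cite{KLPR24} and \cite[Section 3]{BD25}, with an explicit radius.

\begin{cor}\label{cor-ball}
Every $\Lambda\in\W(\B)$ with $\norm{\Lambda-\E_\B}\leq N^{-4}$ is a mixed unitary channel.
\end{cor}

A smaller choice of $\CC$ leaves room for an ancilla. In the next theorem the radius does not depend on $D$ or on $\Theta$.

\begin{thm}\label{thm-ball}
Suppose that all multiplicities of $\B\subseteq\M N$ are at least $3m$. Let $\Lambda\in\W(\B)$ satisfy $\norm{\Lambda-\E_\B}\leq N^{-4}$. Then $\Lambda\otimes\Theta$ is mixed unitary for every $D$ and every $\Theta\in\St_m(D)$.
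\end{thm}

\begin{proof}
Split $\C^{\mu_i}=(\C^2\otimes\C^m)\oplus\C^{\mu_i-2m}$ and put $L=\bigoplus_i\C^{n_i}\otimes\C^2$. Then
\[
\C^N=(L\otimes\C^m)\oplus\bigoplus_i\big(\C^{n_i}\otimes\C^{\mu_i-2m}\big).
\]
Define
\[
\CC=\big(\mathrm{End}(L)\otimes I_m\big)\oplus\bigoplus_i\big(\M{n_i}\otimes I_{\mu_i-2m}\big).
\]
This algebra contains $\B$, and its multiplicities are at least $m$.

For any $i,j$, the matrix $Z=(\operatorname{diag}(1,-1)\otimes I_m)\oplus0$ of size $\mu_i\times\mu_j$ belongs to $H_{ij}$, and $\M{n_i\times n_j}\otimes Z\subseteq\CC$. So $Q_{ij}Z=Z$, and $\CC$ is full over $\B$.

By Lemma \ref{lem-supply}(i), $\E_\CC\otimes\Theta$ is mixed unitary. Hence so is every $\Gamma_{g,h}\otimes\Theta$. By Lemma \ref{lem-orbit}, $\Lambda\otimes\Theta$ is a convex combination of these maps.
\end{proof}

\section{Tensor powers of unital quantum channels}

We begin with a quantitative statement, in which the size of the ancilla enters only through its logarithm.

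\begin{thm}\label{thm-quant}
Let $\A\subseteq\M d$ be a unital $C^*$-subalgebra with no rank one projection. Let $m\geq3$, let $\Psi\in\St_m(d)$ fix $\A$, and let $0<\eps<1$. Put $\Phi=(1-\eps)\Psi+\eps\E_\A$. Then $\Phi^{\otimes k}$ is mixed unitary whenever
\[
k\geq\frac{4d^8\lceil\log_2m\rceil}{\eps}.
\]
\end{thm}

\begin{proof}
For $0\leq j\leq n$, let $\Phi_{n,j}$ be the average of the $\binom nj$ tensor products that have $j$ factors equal to $\E_\A$ and $n-j$ factors equal to $\Psi$. Then
\begin{equation}\label{eq-binomial}
\Phi^{\otimes k}=\sum_{j=0}^kp_j\Phi_{k,j},\qquad p_j=\binom kj\eps^j(1-\eps)^{k-j}.
\end{equation}
Put $s=\lceil\log_2m\rceil$ and $b=2s$. If $j\geq s$, the multiplicities of $\A^{\otimes j}$ are at least $2^s\geq m$. Also, all tensor powers of $\Psi$ belong to $\St_m$ by Lemma \ref{lem-basic}(ii). So $\Phi_{k,j}$ is mixed unitary for $j\geq s$, by Lemma \ref{lem-supply}(i).

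We absorb the terms with $j<s$ into the term with $j=b$. Let $p=\sum_{j<s}p_j$. It is enough to prove that
\[
\Gamma=\frac1{p_b+p}\Big(p_b\Phi_{k,b}+\sum_{j<s}p_j\Phi_{k,j}\Big)
\]
is mixed unitary. A uniformly random $j$-subset of a uniformly random $b$-subset of $\{1,\dots,k\}$ is a uniformly random $j$-subset of $\{1,\dots,k\}$. Hence $\Gamma$ is the average, over all choices of $b$ positions for the first factor, of $\Lambda\otimes\Psi^{\otimes(k-b)}$, where
\[
\Lambda=\frac1{p_b+p}\Big(p_b\E_\B+\sum_{j<s}p_j\Phi_{b,j}\Big),\qquad \B=\A^{\otimes b}\subseteq\M N,\quad N=d^{2s}.
\]

The multiplicities of $\B$ are at least $2^{2s}\geq m^2\geq3m$. Each $\Phi_{b,j}$ is a unital channel fixing $\B$. So $\Phi_{b,j}-\E_\B=\Phi_{b,j}\circ(\id-\E_\B)$ has norm at most $1$. It follows that $\Lambda\in\W(\B)$ and $\norm{\Lambda-\E_\B}\leq p/p_b$.

The hypothesis on $k$ gives $k-b\geq k/2\geq bd^8/\eps$. Thus, for $j<b$,
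\[
\frac{p_j}{p_{j+1}}=\frac{(j+1)(1-\eps)}{(k-j)\eps}\leq\frac b{(k-b)\eps}\leq d^{-8}.
\]
Consequently
\[
\frac p{p_b}\leq\sum_{j=0}^{s-1}d^{-8(b-j)}\leq2d^{-8(s+1)}\leq d^{-8s}=N^{-4}.
\]
By Theorem \ref{thm-ball}, $\Lambda\otimes\Psi^{\otimes(k-b)}$ is mixed unitary, and therefore so is $\Gamma$.
\end{proof}

To apply this to an arbitrary element of $\F(d)$, we must pass from approximate ancillas to exact ones. The ball serves for this too.

\begin{lem}\label{lem-exact}
Let $\Psi\in\F(d)$ fix a unital $C^*$-subalgebra $\A$, and let $0<\eta\leq1$. Then $(1-\eta)\Psi+\eta\E_\A\in\St_m(d)$ for all large $m$.
\end{lem}

\begin{proof}
We first show that $\Psi$ is a limit of channels $\Phi_v$ that fix $\A$. Let $u\in\M d\otimes\M n$ be a unitary with $\norm{\Phi_u-\Psi}\leq\gamma$. For every unitary $w\in\A$,
\[
\norm{u-(w^*\otimes I)u(w\otimes I)}_2^2=2-2\operatorname{Re}\tau\big(w^*\Phi_u(w)\big)\leq2\gamma .
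\]
Average over $w$. The result is the orthogonal projection $a$ of $u$ onto $\A'\otimes\M n$. It is a contraction, and $1-\norm a_2^2=\norm{u-a}_2^2\leq2\gamma$. Write $a=v|a|$ with $v$ a unitary in $\A'\otimes\M n$. Then
\[
\norm{v-a}_2^2=\tau\big((I-|a|)^2\big)\leq\tau(I-|a|^2)\leq2\gamma .
\]
So $\norm{u-v}_2\leq2\sqrt{2\gamma}$. The channel $\Phi_v$ fixes $\A$, and $\norm{\Phi_u(X)-\Phi_v(X)}_2\leq2\norm X\norm{u-v}_2$. Letting $\gamma\to0$ proves the assertion.

Together with Lemma \ref{lem-basic}(iii), this yields channels $\Psi_\mu\in\N_\mu(d)$, one for every $\mu$, that fix $\A$ and converge to $\Psi$ as $\mu\to\infty$. Now
\begin{equation}\label{eq-correction}
(1-\eta)\Psi+\eta\E_\A=(1-\eta)\Psi_\mu+\eta\Lambda_\mu,\qquad \Lambda_\mu=\E_\A+\frac{1-\eta}\eta(\Psi-\Psi_\mu)\in\W(\A).
\end{equation}
For all large $\mu$, Corollary \ref{cor-ball} gives $\Lambda_\mu\in\MU(d)\subseteq\N_\mu(d)$. So the left side of \eqref{eq-correction} lies in $\N_\mu(d)$ for all large $\mu$.
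\end{proof}

The channels in $\F(d)$ that fix $\A$ form a convex set containing $\E_\A$. The next theorem decides the AQBP for every point of its relative interior.

\begin{thm}\label{thm-faces}
Let $\Psi\in\F(d)$ fix a unital $C^*$-subalgebra $\A$. Let $0<\eps\leq1$ and $\Phi=(1-\eps)\Psi+\eps\E_\A$.
\begin{enumerate}
\item If $\A$ contains no rank one projection, then $\Phi$ has eventually mixed unitary tensor powers.
\item If $\A$ contains a rank one projection, then $\Phi$ has the AQBP if and only if $\Phi$ is mixed unitary.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Put $\eta=\eps/(2-\eps)$ and $\Psi'=(1-\eta)\Psi+\eta\E_\A$. Then $\Phi=(1-\frac\eps2)\Psi'+\frac\eps2\E_\A$. By Lemma \ref{lem-exact}, $\Psi'\in\St_m(d)$ for some $m\geq3$, so Theorem \ref{thm-quant} applies.

(ii) Here $\Phi$ fixes a rank one projection. Apply Proposition \ref{prop-obstruction}(ii).
\end{proof}

Taking $\A=\C I_d$ gives the main result.

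\begin{thm}\label{thm-main}
Every channel in the interior of $\F(d)$ has eventually mixed unitary tensor powers. The closure of the set of channels on $\M d$ with the AQBP is $\F(d)$. For a unital channel $\Phi$ that is not on the boundary of $\F(d)$, the following are equivalent:
\begin{enumerate}
\item $\Phi\in\F(d)$;
\item $\Phi$ has eventually mixed unitary tensor powers;
\item some tensor power of $\Phi$ is mixed unitary;
\item $\Phi$ has the AQBP.
\end{enumerate}
\end{thm}

\begin{proof}
If $\Phi$ is an interior point, then $\Psi=(\Phi-\eps\delta_d)/(1-\eps)$ belongs to $\F(d)$ for small $\eps>0$. Theorem \ref{thm-faces}(i), with $\A=\C I_d$, proves the first statement. By Corollary \ref{cor-ball}, the convex set $\F(d)$ has nonempty interior, so it is the closure of its interior. With Proposition \ref{prop-obstruction}(i), this proves the second statement.

Off the boundary, (i) implies (ii) by the first statement. Clearly (ii) implies (iii) and (iv). Each of these implies (i), by Proposition \ref{prop-obstruction}(i).
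\end{proof}

\begin{rmk}
Suppose that the channel $\Psi$ in Theorem \ref{thm-faces}(i) lies in $\N_n(d)$. In \eqref{eq-correction} we can then arrange $\norm{\Psi-\Psi_\mu}\leq2n/\mu$, so $m=\lceil4nd^4/\eps\rceil$ will do. Hence $O\big(d^8\eps^{-1}\log(nd/\eps)\big)$ copies suffice. In the other direction, if $\Phi^{\otimes k}$ is mixed unitary, then $\Phi\in\N_{d^{k-1}}(d)$. So the number of copies is always at least the logarithm, to base $d$, of the smallest ancilla dimension of $\Phi$.
\end{rmk}

Watrous \cite{Wat09} showed that $p\Phi+(1-p)\delta_d$ is mixed unitary for every unital channel $\Phi$ when $0\leq p\leq1/(d^2-1)$. For tensor powers we obtain a range of $p$ that does not depend on $d$.

\begin{cor}\label{cor-noise}
Let $\Phi$ be any unital channel on $\M d$, and let $0\leq p<1/8$. Then $p\Phi+(1-p)\delta_d$ has eventually mixed unitary tensor powers.
\end{cor}

\begin{proof}
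By Theorem \ref{thm-faces}(i), it suffices to show that $\frac18\Phi+\frac78\delta_d\in\F(d)$. Write $\Phi=\sum_{i=1}^r\Ad_{K_i}$, so that $\sum_iK_i^*K_i=\sum_iK_iK_i^*=I$. Let $\ell_1,\dots,\ell_r$ be the generators of the free group on $r$ letters in its left regular representation. The Haagerup--Pisier inequality \cite[Proposition 1.1]{HP93} states that
\[
\Big\lVert\sum_iK_i\otimes\ell_i\Big\rVert\leq2\max\Big\{\Big\lVert\sum_iK_i^*K_i\Big\rVert^{1/2},\Big\lVert\sum_iK_iK_i^*\Big\rVert^{1/2}\Big\}=2 .
\]
The von Neumann algebra of a free group embeds, preserving the trace, in a tracial ultraproduct of matrix algebras \cite{Was76}. Lift the contraction $\frac12\sum_iK_i\otimes\ell_i$ and pass to a subsequence. We obtain contractions $A_n\in\M d\otimes\M{m_n}$ such that, for all $X\in\M d$,
\[
(\id\otimes\tau)\big(A_n^*(X\otimes I)A_n\big)\to\tfrac14\Phi(X),\qquad(\id\otimes\tau)(A_nA_n^*)\to\tfrac14I .
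\]

For unitaries $V,W\in\M d\otimes\M{m_n}$, the block matrix
\[
u=\begin{bmatrix}A_n&(I-A_nA_n^*)^{1/2}V\\ W(I-A_n^*A_n)^{1/2}&-WA_n^*V\end{bmatrix}
\]
is a unitary in $\M d\otimes\M{2m_n}$. Moreover, $\Phi_u(X)$ is half the sum of $(\id\otimes\tau)(B^*(X\otimes I)B)$ over its four blocks $B$. Average over independent Haar distributed $V$ and $W$. As $n\to\infty$, the four terms converge to $\frac14\Phi$, $\frac34\delta_d$, $\frac34\delta_d$ and $\frac14\delta_d$. Hence $\frac18\Phi+\frac78\delta_d\in\F(d)$.
\end{proof}

\section{Boundary points and Holevo--Werner channels}

The boundary of $\F(d)$ can contain channels without the AQBP. Examples are the Schur channels in $\F(d)\setminus\MU(d)$, such as the one in \cite[Example 3.3]{HM11}. We now show that a finite-dimensional ancilla is sufficient for the AQBP when the span of the Kraus operators is large enough. The comparison of binomial laws in the proof is a version, for channels, of the convex split lemma of Anshu, Devabathini and Jain \cite{ADJ17}.

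\begin{thm}\label{thm-boundary}
Let $\Phi\in\N_m(d)$. Suppose that the span of the Kraus operators of $\Phi$ contains $\A'$, where $\A$ is a unital $C^*$-subalgebra with no rank one projection. Then
\[
\beta(\Phi^{\otimes k})=O\big(k^{-1/2}\log k\big).
\]
In particular, every channel in $\bigcup_m\N_m(d)$ with an invertible Choi matrix has the AQBP.
\end{thm}

\begin{proof}
The Kraus operators of $\E_\A$ lie in $\A'$. So the range of the Choi matrix of $\E_\A$ is contained in that of $\Phi$, and $\Phi-\eps\E_\A$ is CP for some $0<\eps<1$. Thus $\Phi=(1-\eps)\Psi+\eps\E_\A$ for a unital channel $\Psi$, which need not lie in $\F(d)$. The expansion \eqref{eq-binomial} is still valid.

For $0\leq t<k$, let $\Gamma_t$ be the average of $\E_\A^{\otimes t}\otimes\Phi^{\otimes(k-t)}$ over all choices of the $t$ positions. Lemma \ref{lem-basic}(ii) and Lemma \ref{lem-supply}(ii) give $\beta(\Gamma_t)\leq2m/2^t$. On the other hand,
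\[
\Gamma_t=\sum_j\mathbb P(t+B_{k-t}=j)\,\Phi_{k,j},
\]
where $B_n$ is a binomial random variable with parameters $n$ and $\eps$. Since $\mathbb P(1+B_{n-1}=j)=\frac j{n\eps}\mathbb P(B_n=j)$, the $\ell^1$ distance between the laws of $1+B_{n-1}$ and $B_n$ is
\[
\mathbb E\Big|1-\frac{B_n}{n\eps}\Big|\leq\frac{\sqrt{\operatorname{Var}B_n}}{n\eps}\leq\frac1{\sqrt{n\eps}} .
\]
So $\norm{\Gamma_{r+1}-\Gamma_r}_\cb\leq((k-r)\eps)^{-1/2}$. As $\Gamma_0=\Phi^{\otimes k}$, we conclude that
\[
\beta(\Phi^{\otimes k})\leq\frac t{\sqrt{(k-t)\eps}}+\frac{2m}{2^t}.
\]
Take $t=\lceil\log_2k\rceil$. For the last statement, take $\A=\C I_d$.
\end{proof}

The Holevo--Werner channels and their mixtures are
\[
W_d^\pm(X)=\frac{\tr(X)I_d\pm X^\T}{d\pm1},\qquad T_{d,\lambda}=\lambda W_d^++(1-\lambda)W_d^-,\quad0\leq\lambda\leq1 .
\]
The Choi matrices of $W_d^+$ and $W_d^-$ are multiples of the projections onto the symmetric and the antisymmetric subspace. So the Choi matrix of $T_{d,\lambda}$ is invertible for $0<\lambda<1$. Also $T_{d,(d+1)/(2d)}=\delta_d$. We use two published results.
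\begin{itemize}
\item[(a)] For even $d$, every $T_{d,\lambda}$ is mixed unitary. For odd $d$, it is mixed unitary if and only if $\lambda\geq1/d$ \cite{MW09}.
\item[(b)] For $\lambda<2/27$, the channel $T_{3,\lambda}$ is not factorizable, and in particular it is not in $\F(3)$ \cite[Section 5]{HM15}.
\end{itemize}

We also recall two constructions from \cite[Section 5]{HM15}. First, let $F\in\M3\otimes\M3$ be the flip and let $P$ be the projection onto $\sum_ie_i\otimes e_i$. Then $u=F-2P$ is unitary, with blocks $u_{ij}=E_{ji}-\frac23E_{ij}$. A direct computation gives
\begin{equation}\label{eq-227}
\Phi_u(X)=\tfrac{13}{27}\tr(X)I_3-\tfrac49X^\T=T_{3,2/27}(X).
\end{equation}

Second, let $\mathbb A_n\subseteq\M n$ be the space of antisymmetric matrices. Then
\begin{equation}\label{eq-antisym}
\mathbb A_n\otimes\M4\text{ contains a unitary for every }n\geq4 .
\end{equation}
For even $n$, the space $\mathbb A_n$ itself contains one. For $n=5$, take anticommuting self-adjoint unitaries $v_1,\dots,v_5\in\M4$. Let $\sigma$ be the circulant matrix with first row $\frac12(0,\omega,\bar\omega,\bar\omega,\omega)$, where $\omega=e^{2\pi i/3}$. It is a symmetric unitary with zero diagonal, so $\sum_{i,j}E_{ij}\otimes\sigma_{ij}v_iv_j$ is as required. Direct sums give the remaining cases.

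\begin{thm}\label{thm-HW}
The following hold.
\begin{enumerate}
\item $T_{3,\lambda}$ has the AQBP if and only if $\lambda\geq2/27$. For $\lambda>2/27$, it has eventually mixed unitary tensor powers.
\item For odd $d\geq5$ and every $\lambda>0$, $T_{d,\lambda}$ has eventually mixed unitary tensor powers.
\item For odd $d\geq13$, the channel $W_d^-$ has the AQBP. In fact, $\beta\big((W_d^-)^{\otimes k}\big)\leq2(1-8/d)^k$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) For $\lambda<2/27$, use (b) and Proposition \ref{prop-obstruction}(i). For $\lambda=2/27$, use \eqref{eq-227} and Theorem \ref{thm-boundary}. For $2/27<\lambda<1/3$, we have $T_{3,\lambda}=(1-\eps)T_{3,2/27}+\eps\delta_3$ with $0<\eps<1$, so Theorem \ref{thm-faces}(i) applies. For $\lambda\geq1/3$, use (a).

For the other parts we use the twirl of \cite{MW09,HM15}. For $S\subseteq\{1,\dots,k\}$ and $K\in\M d^{\otimes k}$, let $K_S$ be the component of $K$ that is symmetric in the factors in $S$ and antisymmetric in the others. Let $W^S$ be the tensor product with $W_d^+$ at the positions in $S$ and $W_d^-$ elsewhere. The $2^k$ components lie in inequivalent irreducible subspaces for the action $K\mapsto V^\T KV$, where $V=V_1\otimes\dots\otimes V_k$ is a product of unitaries. Schur's lemma, applied to Choi matrices, gives
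\begin{equation}\label{eq-twirl}
\int\Ad_{V^\T KV}\,dV=\sum_S\norm{K_S}_2^2\,W^S .
\end{equation}

(ii) Let $u\in\mathbb A_d\otimes\M4$ be unitary. The Kraus operators of $\Phi_u$ lie in $\mathbb A_d$. By \eqref{eq-twirl} with $k=1$, the average of $\Phi_{(V^\T\otimes I)u(V\otimes I)}$ is $W_d^-$. Thus $W_d^-\in\N_4(d)$. For $0<\lambda<1/d$, the channel $T_{d,\lambda}$ is a proper convex combination of $W_d^-$ and $\delta_d$, so Theorem \ref{thm-faces}(i) applies. For $\lambda\geq1/d$, use (a).

(iii) Split $\C^d=\C^8\oplus\C^{d-8}$. Then $(\C^d)^{\otimes k}$ is the direct sum of $2^k$ subspaces $\C^{d_1}\otimes\dots\otimes\C^{d_k}$, with $d_j\in\{8,d-8\}$. Consider one in which the summand $\C^8$ occurs, say $d_k=8$.

By \eqref{eq-antisym}, there are unitaries $u_j\in\mathbb A_{d_j}\otimes\M4$ for $j<k$. Let them act on different factors $\C^{d_j}$ and on a common copy of $\C^4$. Their product is a unitary
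\[
X\in\mathbb A_{d_1}\otimes\dots\otimes\mathbb A_{d_{k-1}}\otimes\M4 .
\]
Its partial transpose $X^\Gamma$ on the last factor equals $(-1)^{k-1}X^\T$, so it is unitary too. For $x\in\M4$, the matrix $x\otimes E_{12}-x^\T\otimes E_{21}$ lies in $\mathbb A_8$. Hence $X\otimes E_{12}-X^\Gamma\otimes E_{21}$ is a unitary in $\mathbb A_{d_1}\otimes\dots\otimes\mathbb A_{d_k}$.

Let $U$ be the direct sum of these unitaries and of the identity on $(\C^{d-8})^{\otimes k}$. Then $U$ is unitary and $\norm{U_\emptyset}_2^2=1-(1-8/d)^k$. By \eqref{eq-twirl}, the twirl of $\Ad_U$ is a mixed unitary channel within $2(1-8/d)^k$ of $W^\emptyset=(W_d^-)^{\otimes k}$.
\end{proof}

\begin{rmk}\label{rmk-open}
We do not know whether $W_d^-$ has the AQBP for $d\in\{5,7,9,11\}$, or whether some tensor power of $T_{3,2/27}$ is exactly mixed unitary. We also do not know whether Theorem \ref{thm-boundary} extends to boundary points that have an invertible Choi matrix but no finite-dimensional ancilla.
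\end{rmk}

\section{Undecidability of the asymptotic quantum Birkhoff property}

Theorem \ref{thm-main} shows that a test for the AQBP would locate the set $\F(d)$. We now show that this is impossible. Call a map \emph{rational} if its Choi matrix has entries in $\mathbb Q(i)$. We use the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen in its synchronous form. For this form see \cite[Theorem 3.4]{GH24}, together with the tracial description of synchronous strategies in \cite{KPS18}.

\begin{thm}[\cite{JNVWY}]\label{thm-mip}
There is an algorithm that assigns to each Turing machine $M$ integers $n,r\geq1$ and rational numbers $c(x,y,a,b)\geq0$, for $x,y\leq n$ and $a,b\leq r$, with the following property. Let
\[
\omega_M=\sup\sum_{x,y,a,b}c(x,y,a,b)\,\tau_m(P^x_aP^y_b),
\]
where the supremum is over all $m$ and all projections $P^x_a\in\M m$ with $\sum_aP_a^x=I$ for every $x$. Then $\omega_M=1$ if $M$ halts, and $\omega_M\leq1/2$ otherwise.
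\end{thm}

We encode $\omega_M$ by linear functions of a channel. The device of forcing projections through linear relations among unitaries is taken from the study of matrices of unitary moments; see \cite{DJ11,MR20}.

\begin{lem}\label{lem-encode}
From $M$ one can compute a dimension $d$ and rational affine functions $\ell,q$ on $\W(d)$ such that
\[
h(C)=\max_{\Phi\in\F(d)}\big(\ell(\Phi)-Cq(\Phi)\big)
\]
decreases to $\omega_M$ as $C\to\infty$.
\end{lem}

\begin{proof}
Let $d=2nr+1$. Index the basis of $\C^d$ by the symbols $0$, $xa$ and $(xa)'$, where $x\leq n$ and $a\leq r$. For a unitary $u\in\M d\otimes\M m$, let $z_j\in\M m$ be its $j$th diagonal block. Each $z_j$ is a contraction, and every family of unitaries arises in this way. The $(j,l)$ entry of $\Phi_u(E_{jl})$ is $\tau(z_j^*z_l)$. Therefore the formulas
\begin{align*}
\ell(\Phi_u)&=\frac14\sum_{x,y,a,b}c(x,y,a,b)\operatorname{Re}\tau\big((z_0+z_{xa})^*(z_0+z_{yb})\big),\\
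q(\Phi_u)&=\sum_j\big(1-\norm{z_j}_2^2\big)+\sum_{x,a}\norm{5z_{(xa)'}-3z_{xa}-4iz_0}_2^2+\sum_x\Big\lVert\sum_a(z_0+z_{xa})-2z_0\Big\rVert_2^2
\end{align*}
define rational affine functions on $\W(d)$. We have $q\geq0$ on $\F(d)$, so $h$ is nonincreasing.

Given projections $P_a^x$ as in Theorem \ref{thm-mip}, take the unitaries
\[
z_0=I,\qquad z_{xa}=2P^x_a-I,\qquad z_{(xa)'}=(3z_{xa}+4iI)/5 .
\]
Then $q=0$, and $\ell$ is the sum that defines $\omega_M$. So $h(C)\geq\omega_M\geq0$ for all $C$.

Conversely, for each $C\in\mathbb N$ use Lemma \ref{lem-basic}(iv) to choose $u_C$ with $(\ell-Cq)(\Phi_{u_C})\geq h(C)-1/C$. Since $\ell$ is bounded on $\F(d)$, we have $q(\Phi_{u_C})\to0$. Pass to a tracial ultraproduct of the ancilla algebras. The diagonal blocks define contractions $z_j$ for which every term of $q$ vanishes. In particular $\norm{z_j}_2=1$, so the $z_j$ are unitary.

Put $s=z_0^*z_{xa}$. Both $s$ and $(3s+4iI)/5=z_0^*z_{(xa)'}$ are unitary. As
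\[
(3s+4iI)^*(3s+4iI)=25I+12i(s^*-s),
\]
we get $s=s^*$. Thus $P_a^x=(I+z_0^*z_{xa})/2$ is a projection. The last term of $q$ gives $\sum_aP^x_a=I$.

Such families lift to families of the same kind in the matrix algebras. Indeed, lift $\sum_aaP_a^x$ to a bounded self-adjoint sequence, and take its spectral projections for the $r$ intervals separated by the points $\frac32,\dots,r-\frac12$. It follows that, along the ultrafilter,
\[
\lim h(C)\leq\lim\ell(\Phi_{u_C})=\sum_{x,y,a,b}c(x,y,a,b)\,\tau(P^x_aP^y_b)\leq\omega_M .\qedhere
\]
\end{proof}

\begin{thm}\label{thm-undecidable}
Given a dimension $d$ and a rational unital channel $\Phi$ on $\M d$, each of the following questions is undecidable.
\begin{enumerate}
\item Does $\Phi$ have the AQBP?
\item Does $\Phi$ have eventually mixed unitary tensor powers?
\item Is some tensor power of $\Phi$ mixed unitary?
\end{enumerate}
Moreover, no computable function of $\Phi$ bounds the least $k$ for which $\Phi^{\otimes k}$ is mixed unitary, over all rational $\Phi$ for which such a $k$ exists.
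\end{thm}

\begin{proof}
Suppose that an algorithm decides one of the three questions. By Theorem \ref{thm-main}, it accepts every rational channel in the interior of $\F(d)$. By Proposition \ref{prop-obstruction}(i), it rejects every rational channel outside $\F(d)$.

Fix a rational $\eta\in(0,1)$. The space $\W(d)$ is defined by rational linear equations. So we can compute a finite set of its rational points such that every unital channel is within $\eta d^{-4}/2$ of one of them. Discard the points that are not CP, run the algorithm on the others, and let $R$ be the set of accepted points. Then $R\subseteq\F(d)$.

Let $\Phi\in\F(d)$. By Corollary \ref{cor-ball} and convexity, $\F(d)$ contains the ball in $\W(d)$ of radius $\eta d^{-4}$ around $(1-\eta)\Phi+\eta\delta_d$. One of the chosen points lies in the interior of this ball, and so it is accepted. Hence $\Phi$ is within $2\eta$ of $R$. We can therefore compute the maximum over $\F(d)$ of any rational affine function, to any precision and uniformly in $d$.

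Given a Turing machine $M$, compute the numbers $h(1),h(2),\dots$ of Lemma \ref{lem-encode} to within $1/8$. Stop as soon as a computed value is less than $3/4$. By Theorem \ref{thm-mip}, this procedure stops if and only if $M$ does not halt. Running it alongside $M$ decides the halting problem, which is impossible.

Finally, for fixed $k$, Carath\'eodory's theorem expresses the condition $\Phi^{\otimes k}\in\MU(d^k)$ as a first order sentence over the reals. Such sentences are decidable by Tarski's theorem. A computable bound on $k$ would therefore decide (iii).
\end{proof}

\end{document}
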